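\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\SS{\mathcal{S}}
\def\DH{\Delta_{\mathbb{H}}}
\def\dv{\mathrm{div}}
\def\d{\mathrm{d}}
\def\de{\partial}
\def\e{\varepsilon}

\begin{document}
\title{Maximum Principle on unbounded domains and\\ De Giorgi's problem for stable solutions\\ in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We characterize the bounded stable solutions of $\DH u+f(u)=0$ in the first Heisenberg group, for every smooth $f$ and with no hypothesis on the energy. A non-constant solution is stable if and only if it is a monotone function of one horizontal variable, or it is strictly monotone along the centre. We deduce a complete answer to De Giorgi's question for monotonicity under horizontal left translations, and the minimality of all bounded stable solutions of the Allen--Cahn equation. For $f\geq0$ we obtain a Liouville theorem in $\HH^1$ and $\HH^2$. The proofs rest on a Maximum Principle on unbounded domains for the linearized operator.
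\end{abstract}

\section{Introduction and main results}\label{sec.intro}
De Giorgi asked whether a bounded entire solution of the Allen--Cahn equation which increases in one direction must depend on a single variable. Such solutions are stable, and the stronger form of the question concerns all bounded stable solutions. See \cite{GG,BCN,AC,FSV} for the Euclidean theory in low dimension. In the Heisenberg group the subject goes back to \cite{BP,BL}. As far as we know, both forms of the question have remained open there even in the lowest dimension, apart from the counterexample of \cite{BL} for the direction of the centre.

In this paper we settle the stable form of the question in the first Heisenberg group, together with its monotone form for horizontal left translations.\bigskip

\noindent We write the points of $\HH^n=\R^{2n}\times\R$ as $\xi=(z,t)$, with $z=(x,y)$, and we set $Jz=(-y,x)$. The group law is
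$$(z,t)\circ(z',t')=\big(z+z',\,t+t'+\tfrac12\langle Jz,z'\rangle\big),$$
and $Q=2n+2$ is the homogeneous dimension. For $i=1,\dots,2n$ we let
$$T=\de_t,\qquad X_i=\de_{z_i}+\tfrac12(Jz)_i\,T,\qquad \widetilde X_i=X_i-(Jz)_i\,T.$$
The $X_i$ are left-invariant and $[X_i,X_j]=\langle Je_i,e_j\rangle T$. The fields $\widetilde X_i$ and $T$ generate the left translations, so they commute with every $X_j$. Gradient and divergence are always horizontal:
$$\nabla=(X_1,\dots,X_{2n}),\qquad \dv B=\sum_iX_iB_i,\qquad \DH=\dv\,\nabla.$$
Our equation is
\begin{equation}\label{eq.main}
\DH u+f(u)=0\qquad\text{in }\HH^n,
\end{equation}
and the following two hypotheses are in force throughout:
\begin{itemize}
\item[(H1):] $f\in C^\infty(\R)$;
\item[(H2):] $u\in C^\infty(\HH^n)$ is a bounded solution of \eqref{eq.main}.
\end{itemize}
We denote by $L:=\DH+f'(u)$ the linearized operator, and we call \emph{Jacobi field} any smooth solution of $Lh=0$ in $\HH^n$. For instance, $Tu$ and $\widetilde X_iu$ are Jacobi fields, while in general $X_iu$ is not.

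\begin{definition}\label{def.stable}
The solution $u$ is \emph{stable} if
$$\int_{\HH^n}\big(|\nabla\varphi|^2-f'(u)\varphi^2\big)\,\d\xi\geq0\qquad\text{for all }\varphi\in C_0^\infty(\HH^n).$$
It is \emph{planar} if $u(z,t)=U(\langle a,z\rangle)$, with $|a|=1$ and $U'>0$ on $\R$.
\end{definition}
Stability is equivalent to the existence of a positive Jacobi field (Lemma \ref{lem.positive} in the Appendix). Our main result is the following.

\begin{theorem}\label{thm.main}
Let $n=1$ and let $u$ be non-constant. Then $u$ is stable if and only if one of the following holds:
\begin{itemize}
\item[\emph{(i)}] $u$ is planar;
\item[\emph{(ii)}] $\de_tu>0$ in $\HH^1$, or $\de_tu<0$ in $\HH^1$.
\end{itemize}
Moreover, if $u$ is stable, $\de_tu$ is a constant multiple of each positive Jacobi field.
\end{theorem}
Both alternatives occur for $f(s)=s-s^3$. The first is realized by $\tanh(x/\sqrt2)$, and the second by the solution constructed in \cite{BL}. The theorem shows that monotonicity along the centre is the only way in which the stable De Giorgi property can fail. In particular, a non-constant stable solution is planar as soon as $\de_tu$ vanishes at one point.\medskip

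We obtain Theorem \ref{thm.main} from a Maximum Principle. The next notion is modelled on the one used by Biagi and Lanconelli \cite{BiLa}.

\begin{definition}\label{def.MP}
An open set $\Omega\subseteq\HH^n$ is a \emph{maximum principle set} (MP set) \emph{for $u$} if the following holds. Whenever $h\in C^2(\Omega)$ and $C_0\geq0$ satisfy
\begin{equation}\label{eq.MP}
\begin{cases}
Lh\geq0\quad\text{and}\quad h\leq C_0|Tu| & \text{in }\Omega,\\
\limsup_{\xi\to\xi_0}h(\xi)\leq0 & \text{for every }\xi_0\in\de\Omega,
\end{cases}
\end{equation}
one has $h\leq0$ in $\Omega$.
\end{definition}
Our criterion involves two weighted integrals. We set
$$\varrho(z,t):=(1+|z|^4+16t^2)^{1/4},\qquad \eta_R:=\exp(-\varrho/R)\quad(R\geq2).$$
Then $|\nabla\varrho|\leq1$, so that $|\nabla\eta_R|\leq\eta_R/R$; moreover $\int\eta_R^2\,\d\xi\leq CR^Q$. We define
$$\EE(R):=\int_{\HH^n}|\nabla u|^2\eta_R^2\,\d\xi,\qquad \SS(R):=\int_{\HH^n}(Tu)^2\eta_R^2\,\d\xi.$$
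Since $\nabla u$ and $Tu$ are bounded, both quantities are $O(R^Q)$. Here and below, $C$ denotes positive constants which may depend on $n$, $f$ and $u$, but never on $R$.

\begin{theorem}\label{thm.MP}
Let $n\geq1$, let $u$ be stable and assume that (with $1/0=\infty$)
\begin{equation}\label{eq.series}
\sum_{j=1}^\infty\frac{4^j}{\SS(2^j)}=\infty.
\end{equation}
Then every open set $\Omega\neq\HH^n$ is an MP set for $u$. As a consequence, $Tu$ is a constant multiple of each positive Jacobi field.
\end{theorem}
In $\HH^1$ the trivial bound is $\SS(R)\leq CR^4$, whereas \eqref{eq.series} calls for something like $\SS(R)\leq CR^2\log R$. The next two theorems close this gap. The first one says that, for stable solutions, $Tu$ is smaller than $\nabla u$ by almost a full power of $R$.

\begin{theorem}\label{thm.vertical}
Let $n\geq1$ and let $u$ be stable. Then
$$\SS(R)\leq C\,\frac{\log^2R}{R^2}\,\EE(R)\qquad\text{for every }R\geq2.$$
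\end{theorem}

\begin{theorem}\label{thm.energy}
Let $n\geq1$ and let $u$ be stable. Then
$$\EE(R)\leq C\,\frac{R^Q}{\log R}\qquad\text{for every }R\geq2.$$
\end{theorem}
These three statements are proved in Sections \ref{sec.MP}--\ref{sec.energy}. They give the main result at once.

\begin{proof}[Proof (of Theorem \ref{thm.main})]
Let $u$ be stable and let $\omega$ be a positive Jacobi field. Since $Q=4$, Theorems \ref{thm.vertical} and \ref{thm.energy} yield $\SS(R)\leq CR^2\log R$. Thus \eqref{eq.series} holds, by comparison with the harmonic series, and Theorem \ref{thm.MP} gives $Tu=\kappa\omega$ for some $\kappa\in\R$. If $\kappa\neq0$, we have (ii). If $\kappa=0$, then $u$ does not depend on $t$, and it is planar by Lemma \ref{lem.flat}.

Conversely, $U'(\langle a,z\rangle)$ in case (i) and $|Tu|$ in case (ii) are positive Jacobi fields, so $u$ is stable.
\end{proof}

We now turn to De Giorgi's question in a horizontal direction. Up to a rotation, we may consider the left translations $s\mapsto(se_1,0)\circ\xi$, whose generator is $\widetilde X_1=\de_x+\frac y2\de_t$.

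\begin{theorem}\label{thm.horizontal}
Let $n=1$ and assume that $\widetilde X_1u>0$ in $\HH^1$. Then either $u$ is planar, or there is $\beta\neq0$ such that
\begin{equation}\label{eq.lift}
u(x,y,t)=v\big(y-\beta,\;t-\tfrac12xy+\beta x\big),
\end{equation}
where $v=v(r,s)$ is a bounded solution of the Grushin problem
\begin{equation}\label{eq.grushin}
v_{rr}+r^2v_{ss}+f(v)=0,\qquad \beta v_s>0\qquad\text{in }\R^2.
\end{equation}
Conversely, each such $v$ gives, through \eqref{eq.lift}, a solution with $\widetilde X_1u>0$. If, besides $\widetilde X_1u>0$, one has $\de_xu\geq0$ in $\HH^1$ or $X_1u\geq0$ in $\HH^1$, then $u$ is planar.
\end{theorem}
\begin{proof}
Since $\widetilde X_1u$ is a positive Jacobi field, $u$ is stable and $Tu=\kappa\widetilde X_1u$ by Theorem \ref{thm.main}. If $\kappa=0$, then $u$ is planar. Otherwise, with $\beta=1/\kappa$, the function $u$ is annihilated by $\de_x+(\frac y2-\beta)\de_t$, so it has the form \eqref{eq.lift}. For any function of this form,
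$$X_1u=-r\,v_s,\qquad X_2u=v_r,\qquad \widetilde X_1u=\beta v_s,\qquad \de_xu=(\beta-\tfrac y2)\,v_s,$$
and $\DH u=v_{rr}+r^2v_{ss}$. This proves \eqref{eq.grushin} and the converse. It also shows that $X_1u$ and $\de_xu$ change sign in the non-planar case.
\end{proof}
For $f(s)=s-s^3$, problem \eqref{eq.grushin} has bounded solutions, by a theorem of Birindelli and Valdinoci \cite{BV}. Hence the exceptional family in Theorem \ref{thm.horizontal} is not empty.\medskip

Two further consequences are proved in Section \ref{sec.applications}. We fix a primitive $F$ of $f$ and write
$$I[v]:=\tfrac12|\nabla v|^2-F(v).$$
We call $u$ a \emph{minimizer} if $\int(I[v]-I[u])\,\d\xi\geq0$ for every locally Lipschitz $v$ such that $v-u$ has compact support.

\begin{corollary}\label{cor.AC}
Let $n=1$, $f(s)=s-s^3$ and $F(s)=-\frac14(1-s^2)^2$. If $u$ is stable, then it is a minimizer, and $\int_{\{\varrho<R\}}I[u]\,\d\xi\leq CR^3$ for $R\geq2$.
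\end{corollary}

\begin{theorem}\label{thm.liouville}
Let $n\in\{1,2\}$ and $f\geq0$. If $u$ is stable, then it is constant.
\end{theorem}

Let us compare these results with earlier ones. Birindelli and Prajapat \cite{BP} obtained one-dimensional symmetry by the sliding method, for nonlinearities of Allen--Cahn type, when $u\to\pm1$ \emph{uniformly} in a horizontal direction. The closest works on stable solutions are \cite{FV,BFV}. Ferrari and Valdinoci \cite{FV} proved a geometric inequality for stable solutions in $\HH^1$. Birindelli, Ferrari and Valdinoci \cite{BFV} brought the right-invariant fields into the problem, and we follow them in using $\widetilde X_iu$ as Jacobi fields. The rigidity statements in those papers require growth conditions on the energy, while ours require none.

Theorem \ref{thm.main} has a geometric counterpart in the classification of complete stable area-stationary $C^2$ surfaces of $\HH^1$ \cite{HRR}: each of them is a vertical plane or a $t$-graph. In $\R^3$, the bounded stable solutions of the Allen--Cahn equation were classified only very recently (see the account in \cite{Lee}); those results play no part here. Theorem \ref{thm.liouville} is a sub-elliptic analogue of a theorem of Dupaigne and Farina \cite{DF}.

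Our argument has some resemblance to that of \cite{BiLa}. There, for operators of the form $V^{-1}\mathrm{div}(VA\nabla)$, a Maximum Principle on an unbounded set is reduced by gluing to a property at infinity of entire subharmonic functions. That property is then proved by cutting space into shells between level sets of the fundamental solution. The Riesz mass controls each shell, except on a small family of balls. After division by a positive Jacobi field $\omega$, our operator $L$ has exactly this form, with $V=\omega^2$. Our shells lie between the level sets of $|\nabla u|/|Tu|$, and our exceptional family consists of horizontal segments. The Riesz representation of \cite{BiLa} is used directly, for Theorem \ref{thm.liouville}.

The cut-off argument of Section \ref{sec:MPproof} is the classical one of \cite{BCN,AC}, in the sharper form found in \cite{Mo}. The idea that a stable solution is almost monotone on most lines appears, for nonlocal minimal surfaces, in \cite{CSV}.

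We do not list the solutions in alternative (ii). We also leave open the case $n\geq2$ for sign-changing $f$, and the case in which only $X_1u>0$ or $\de_xu>0$ is assumed, without stability.\bigskip

\noindent The paper is arranged as follows.
\begin{itemize}
\item Section \ref{sec.MP} derives the Maximum Principle from condition \eqref{eq.series}.
\item Section \ref{sec.shells} estimates $Tu$ by means of the level shells of $|\nabla u|/|Tu|$.
\item Section \ref{sec.energy} gains a logarithm in the energy by discarding exceptional segments.
\item Section \ref{sec.applications} treats the Allen--Cahn equation and non-negative nonlinearities.
\item The Appendix collects the standard facts that we use.
\end{itemize}

\section{Maximum principle sets for the linearized operator}\label{sec.MP}\label{sec:MPproof}
This section contains the proof of Theorem \ref{thm.MP}. In Sections \ref{sec.MP}--\ref{sec.energy} the solution $u$ is stable and $\omega$ is a fixed positive Jacobi field. By fact (A2) in the Appendix, there is $K\geq1$ such that
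\begin{equation}\label{eq.K}
|\nabla\log\omega|\leq K\qquad\text{in }\HH^n.
\end{equation}
We put
$$\d\mu:=\omega^2\,\d\xi,\qquad \dv_\mu B:=\omega^{-2}\,\dv(\omega^2B),\qquad \LL:=\dv_\mu\nabla.$$
Then $L(\omega g)=\omega\,\LL g$ for every $C^2$ function $g$. We start with a gluing lemma in the spirit of \cite[Lemma 2.1]{BiLa}.

\begin{lemma}\label{lem.gluing}
Let $h$ satisfy \eqref{eq.MP} and let $\e>0$. Define $w:=(h/\omega-\e)^+$ in $\Omega$ and $w:=0$ elsewhere. Then $w$ is locally Lipschitz in $\HH^n$, and
\begin{equation}\label{eq.cacc}
\int|\nabla w|^2\zeta^2\,\d\mu\leq4C_0^2\int(Tu)^2|\nabla\zeta|^2\,\d\xi
\end{equation}
for every Lipschitz function $\zeta$ with compact support.
\end{lemma}
\begin{proof}
By the boundary condition, $w$ vanishes near each point of $\de\Omega$. Hence $w$ is locally Lipschitz and $w\zeta^2$ has compact support in $\Omega$. Testing $\LL(h/\omega)\geq0$ with $w\zeta^2$, we get
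$$\int|\nabla w|^2\zeta^2\,\d\mu\leq-2\int w\zeta\,\langle\nabla w,\nabla\zeta\rangle\,\d\mu.$$
The Cauchy--Schwarz inequality and the bound $\omega w\leq C_0|Tu|$ give \eqref{eq.cacc}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm.MP})]
If $Tu\equiv0$ there is nothing to prove. Otherwise the numbers $\theta_j:=4^j/\SS(2^j)$ are finite and positive. Given integers $1\leq k<l$, let $\Theta:=\sum_{j=k+1}^l\theta_j$. Let $\zeta=\psi(\varrho)$, where $\psi$ is continuous, equals $1$ on $[0,2^k]$, vanishes on $[2^l,\infty)$, and decreases linearly by $\theta_j/\Theta$ on $[2^{j-1},2^j]$ for $k<j\leq l$. On $\{2^{j-1}<\varrho<2^j\}$ we have $|\nabla\zeta|\leq2^{1-j}\theta_j/\Theta$ and $\eta_{2^j}\geq\exp(-1)$. Therefore
$$\int(Tu)^2|\nabla\zeta|^2\,\d\xi\leq\frac{C}{\Theta^2}\sum_{j=k+1}^l4^{-j}\theta_j^2\,\SS(2^j)=\frac C\Theta.$$
By \eqref{eq.series}, $\Theta\to\infty$ as $l\to\infty$.

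Now let $h$ satisfy \eqref{eq.MP} in $\Omega\neq\HH^n$, and let $w$ be as in Lemma \ref{lem.gluing}. Letting $l\to\infty$ and then $k\to\infty$ in \eqref{eq.cacc}, we find $\nabla w=0$ a.e. Since $T=[X_1,X_{n+1}]$, the function $w$ is constant. It vanishes outside $\Omega$, so $w\equiv0$. As $\e$ is arbitrary, $h\leq0$ in $\Omega$.

For the last assertion, let $\kappa:=Tu(0)/\omega(0)$. Define $h:=Tu-\kappa\omega$ if $\kappa\geq0$, and $h:=\kappa\omega-Tu$ if $\kappa<0$. Then $h$ is a Jacobi field, $h\leq|Tu|$ and $h(0)=0$. Since $\HH^n\setminus\{0\}$ is an MP set, $h\leq0$. By (A2), a non-negative Jacobi field which vanishes at one point vanishes identically. Hence $h\equiv0$.
\end{proof}

\section{Level shells and the vertical derivative}\label{sec.shells}
Here we prove Theorem \ref{thm.vertical}. We work with
$$\sigma:=\frac{Tu}{\omega},\qquad W:=\frac{\nabla u}{\omega},\qquad D_i:=\nabla W_i+\sigma Je_i\quad(i=1,\dots,2n),$$
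and we write $|D|^2:=\sum_i|D_i|^2$. The first lemma is algebraic. Its main identity is a weighted form of the sub-Riemannian Bochner formula.

\begin{lemma}\label{lem.identities}
One has $\LL\sigma=0$ and, at every point of $\HH^n$,
\begin{align}
&\tfrac12\LL|W|^2=|D|^2-2\langle JW,\nabla\sigma\rangle,\label{eq.bochner}\\
&|W|\,\big(|\sigma|-|D|\big)\leq\tfrac12\big|\nabla|W|^2\big|\leq|W|\,\big(|\sigma|+|D|\big),\label{eq.gradW}\\
&|\sigma|\leq\sqrt2\,|D|+K|W|.\label{eq.core}
\end{align}
\end{lemma}
\begin{proof}
Since $Tu$ and $\widetilde X_iu$ are Jacobi fields, $\LL$ annihilates $\sigma$ and $W_i-(Jz)_i\sigma$. From $\nabla(Jz)_i=-Je_i$ we get
$$\nabla\big(W_i-(Jz)_i\sigma\big)=D_i-(Jz)_i\nabla\sigma.$$
Applying $\dv_\mu$, we obtain
\begin{equation}\label{eq.divD}
\dv_\mu D_i=-\langle Je_i,\nabla\sigma\rangle.
\end{equation}
Moreover, by the definition of $D_i$,
\begin{equation}\label{eq.WD}
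\tfrac12\nabla|W|^2=\sum_iW_iD_i-\sigma JW,
\end{equation}
and this implies \eqref{eq.gradW}.

Let $\delta:=\sum_i\langle Je_i,D_i\rangle$, so that $|\delta|\leq\sqrt{2n}\,|D|$. Every horizontal field $B$ satisfies $\dv(JB)=\sum_i\langle Je_i,\nabla B_i\rangle$. Hence $\dv(JW)=\delta-2n\sigma$ and, by the commutation relations,
$$\dv(J\nabla u)=\tfrac12\sum_{i,j}\langle Je_i,e_j\rangle\,[X_j,X_i]u=-n\,Tu.$$
Since $J\nabla u=\omega JW$, these two formulas give
\begin{equation}\label{eq.sigma}
n\sigma=\delta+\langle\nabla\log\omega,JW\rangle.
\end{equation}
Inequality \eqref{eq.core} follows from \eqref{eq.sigma} and \eqref{eq.K}. Identity \eqref{eq.sigma} also shows that
$$\dv_\mu(JW)=\delta-2n\sigma+2\langle\nabla\log\omega,JW\rangle=-\delta.$$
Using this and \eqref{eq.divD}, we compute
\begin{align*}
\dv_\mu\Big(\sum_iW_iD_i\Big)&=|D|^2-\sigma\delta-\langle JW,\nabla\sigma\rangle,\\
\dv_\mu(\sigma JW)&=-\sigma\delta+\langle JW,\nabla\sigma\rangle.
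\end{align*}
In view of \eqref{eq.WD}, the difference of these two lines is \eqref{eq.bochner}.
\end{proof}

\begin{remark}
If $Tu>0$ and $\omega=Tu$, then $\sigma\equiv1$, and \eqref{eq.bochner} says that $|\nabla u|^2/(Tu)^2$ is $\LL$-subharmonic with Riesz measure $2|D|^2\,\d\mu$. This explains the argument below. We first bound the mass of $|D|^2\,\d\mu$. We then use it to control the $O(\log R)$ dyadic shells on which $1/(2K)\leq|\nabla u|/|Tu|\leq R$. A single logarithmic test function treats all these shells together.
\end{remark}

Fix $R\geq2$ and write
$$\eta:=\eta_R,\qquad \|g\|^2:=\int|g|^2\eta^2\,\d\mu,\qquad b:=\frac{\|W\|}{R}.$$
Thus $\|\sigma\|^2=\SS(R)$ and $b^2=\EE(R)/R^2$. By (A1) and \eqref{eq.K}, the functions $\omega\sigma$, $\omega W$, $\omega\nabla\sigma$, $\omega\nabla W_i$ and $\omega D_i$ are bounded, so their squares are integrable against $\eta^2\,\d\xi$. We shall use the formula
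\begin{equation}\label{eq.parts}
\int\eta^2\,\dv_\mu B\,\d\mu=-2\int\eta\,\langle B,\nabla\eta\rangle\,\d\mu,
\end{equation}
valid for smooth $B$ such that $\omega^2B$ and $\omega^2\dv_\mu B$ are bounded. It follows by truncation from the exponential decay of $\eta$.

\begin{lemma}\label{lem.mass}
One has
\begin{equation}\label{eq.mass}
\|\nabla\sigma\|\leq\frac2R\,\|\sigma\|\qquad\text{and}\qquad\|D\|^2\leq12\,b\|\sigma\|+4b^2.
\end{equation}
\end{lemma}
\begin{proof}
The choice $B=\sigma\nabla\sigma$ in \eqref{eq.parts} gives $\|\nabla\sigma\|^2\leq\frac2R\|\sigma\|\|\nabla\sigma\|$, which is the first inequality. Next we take $B=\frac12\nabla|W|^2$. By \eqref{eq.bochner} and \eqref{eq.gradW},
$$\|D\|^2\leq2\|W\|\|\nabla\sigma\|+\frac2R\,\|W\|\big(\|\sigma\|+\|D\|\big)\leq6b\|\sigma\|+2b\|D\|.$$
Since $2b\|D\|\leq\frac12\|D\|^2+2b^2$, the second inequality follows.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm.vertical})]
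Let $\lambda:=1/(2K)$ and $\Lambda:=2\log(R/\lambda)$; note that $1\leq\Lambda\leq C\log R$. For $\e>0$ we define
$$N_r:=|W|^2+r^2\sigma^2+\e\quad(r=\lambda,R),\qquad\chi:=\log\frac{N_R}{N_\lambda}.$$
Then $\chi$ is smooth, $0\leq\chi\leq\Lambda$, and
$$\nabla\chi=-p\,\nabla|W|^2+2q\,\sigma\nabla\sigma,\qquad p:=\frac1{N_\lambda}-\frac1{N_R},\qquad q:=\frac{R^2}{N_R}-\frac{\lambda^2}{N_\lambda}.$$
We have
\begin{equation}\label{eq.pq}
p\geq0,\qquad p\,|W|^2\leq1,\qquad0\leq q\leq R^2/N_R.
\end{equation}
Using \eqref{eq.gradW}, together with $R^2\sigma^2\leq N_R$ and $2R|\sigma||W|\leq N_R$, we also find
\begin{equation}\label{eq.qterm}
q\,|\sigma|\,|\nabla\sigma|\,\big|\nabla|W|^2\big|\leq2|W||\nabla\sigma|+R\,|\nabla\sigma||D|.
\end{equation}
By \eqref{eq.bochner}, \eqref{eq.gradW}, \eqref{eq.pq} and \eqref{eq.qterm}, the field $B=\frac12\chi\nabla|W|^2$ is admissible in \eqref{eq.parts}. We obtain $I_0=I_1+I_2$, where
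\begin{align*}
I_0&:=\tfrac12\int p\,\big|\nabla|W|^2\big|^2\eta^2\,\d\mu,\\
I_1&:=\int\chi\Big(\big(|D|^2-2\langle JW,\nabla\sigma\rangle\big)\eta^2+\e_0\Big)\,\d\mu,\qquad \e_0:=\eta\,\langle\nabla|W|^2,\nabla\eta\rangle,\\
I_2&:=\int q\,\sigma\,\langle\nabla\sigma,\nabla|W|^2\rangle\,\eta^2\,\d\mu.
\end{align*}

\textsc{Upper bounds for $I_1$ and $I_2$.} By \eqref{eq.gradW}, \eqref{eq.qterm} and the first inequality in \eqref{eq.mass},
\begin{equation}\label{eq.I12}
I_1\leq\Lambda\big(\|D\|^2+6b\|\sigma\|+2b\|D\|\big),\qquad I_2\leq4b\|\sigma\|+2\|\sigma\|\|D\|.
\end{equation}

\textsc{Lower bound for $I_0$.} The first inequality in \eqref{eq.gradW} gives
$$\tfrac12\big|\nabla|W|^2\big|^2\geq2|W|^2\big((|\sigma|-|D|)^+\big)^2\geq|W|^2\big(\sigma^2-2|D|^2\big).$$
Since $p|W|^2\leq1$ and $\sigma^2/N_R\leq R^{-2}$, we deduce
$$I_0\geq\int\frac{\sigma^2|W|^2}{N_\lambda}\,\eta^2\,\d\mu-b^2-2\|D\|^2.$$
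On the set $G:=\{|W|>\lambda|\sigma|\}$, the ratio $|W|^2/N_\lambda$ increases to a limit larger than $1/2$ as $\e\downarrow0$. The bounds \eqref{eq.I12} do not depend on $\e$. Hence
\begin{equation}\label{eq.outer}
\int_G\sigma^2\eta^2\,\d\mu\leq C\Lambda\big(\|D\|^2+b\|\sigma\|+b^2\big)+4\|\sigma\|\|D\|.
\end{equation}

\textsc{The inner region.} Outside $G$ we have $K|W|\leq|\sigma|/2$. Then \eqref{eq.core} gives $\sigma^2\leq8|D|^2$, and so
\begin{equation}\label{eq.inner}
\int_{\HH^n\setminus G}\sigma^2\eta^2\,\d\mu\leq8\|D\|^2.
\end{equation}

We add \eqref{eq.outer} and \eqref{eq.inner}, use $4\|\sigma\|\|D\|\leq\frac12\|\sigma\|^2+8\|D\|^2$, and apply the second inequality in \eqref{eq.mass}. The result is
$$\|\sigma\|^2\leq C\Lambda\big(b\|\sigma\|+b^2\big).$$
As $\Lambda\geq1$, this forces $\|\sigma\|\leq C\Lambda b$, which is the claimed estimate.
\end{proof}

\section{Exceptional segments and growth of the energy}\label{sec.energy}
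We next prove Theorem \ref{thm.energy}. On a horizontal segment where $u$ is monotone, the energy in that direction is bounded independently of the length. The other segments are regarded as exceptional, and their energy is controlled by $|D|^2\,\d\mu$.

For $i\in\{1,\dots,2n\}$ let
$$\gamma_s(z,t):=\big(z+se_i,\;t+\tfrac s2(Jz)_i\big)$$
be the flow of $X_i$. It preserves the Lebesgue measure.

\begin{lemma}\label{lem.segment}
For every $\xi\in\HH^n$ and every $\ell>0$,
$$\int_0^\ell(X_iu)^2(\gamma_s\xi)\,\d s\leq C+\ell^2\exp(2K\ell)\int_0^\ell\big(\omega^2|D|^2\big)(\gamma_s\xi)\,\d s,$$
with $C:=2\sup|u|\,\sup|\nabla u|$.
\end{lemma}
\begin{proof}
Let $g(s):=(X_iu)(\gamma_s\xi)=\frac{\d}{\d s}u(\gamma_s\xi)$. If $g$ has no zero in $[0,\ell]$, then $\int_0^\ell|g|\leq2\sup|u|$, and therefore $\int_0^\ell g^2\leq C$.

If $g$ has a zero in $[0,\ell]$, then so does $s\mapsto W_i(\gamma_s\xi)$. Since $\langle Je_i,e_i\rangle=0$, we have $X_iW_i=\langle D_i,e_i\rangle$. By \eqref{eq.K}, the values of $\omega$ at two points of the segment differ at most by the factor $\exp(K\ell)$. Thus, for $s\in[0,\ell]$,
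$$|g(s)|\leq\omega(\gamma_s\xi)\int_0^\ell|D|(\gamma_r\xi)\,\d r\leq\exp(K\ell)\int_0^\ell\big(\omega|D|\big)(\gamma_r\xi)\,\d r.$$
We conclude by squaring, using the Cauchy--Schwarz inequality and integrating in $s$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm.energy})]
Let $0<\ell\leq R$. Since $|\nabla\varrho|\leq1$, the ratio $\eta_R(\gamma_s\xi)/\eta_R(\xi)$ lies between $\exp(-1)$ and $\exp(1)$ for $s\in[0,\ell]$. We multiply the inequality of Lemma \ref{lem.segment} by $\eta_R^2(\xi)$, integrate in $\xi$ and sum over $i$. Because $\gamma_s$ preserves the measure, we get
$$\ell\,\EE(R)\leq CR^Q+C\ell^3\exp(2K\ell)\,\|D\|^2.$$
The trivial bounds $\|\sigma\|^2,\|W\|^2\leq CR^Q$ and Lemma \ref{lem.mass} give $\|D\|^2\leq CR^{Q-1}$. With $\ell:=(\log R)/(4K)$ we then find
$$\EE(R)\leq C\,\frac{R^Q}{\log R}+C\,R^{Q-1/2}\log^2R\leq C\,\frac{R^Q}{\log R}.\qedhere$$
\end{proof}

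\section{The Allen--Cahn equation and non-negative nonlinearities}\label{sec.applications}
It remains to prove Corollary \ref{cor.AC} and Theorem \ref{thm.liouville}. Both require some information on solutions which are monotone in $t$. The reflection $(x,y,t)\mapsto(x,-y,-t)$ preserves $\DH$ and $|\nabla\cdot|$, so it is enough to consider the case $Tu>0$.

In this case we set $u^s(z,t):=u(z,t+s)$. By (A1), as $s\to\pm\infty$ the solutions $u^s$ converge in $C^\infty_{\mathrm{loc}}$ to bounded solutions $u^\pm$. These are independent of $t$ and satisfy $u^-<u<u^+$. They are stable, since the inequality in Definition \ref{def.stable} passes to the limit. Equation \eqref{eq.main} also gives
\begin{equation}\label{eq.noether}
\de_sI[u^s]=\dv\big(\de_su^s\,\nabla u^s\big).
\end{equation}
We use \eqref{eq.noether} as in the Euclidean arguments of \cite{AC,AAC,JM}.

\begin{proof}[Proof (of Corollary \ref{cor.AC})]
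\textsc{Solutions independent of $t$.} By Lemma \ref{lem.flat} and an elementary analysis of the ODE, such a stable solution is $\pm1$ or $\tanh\big((\langle a,z\rangle-c)/\sqrt2\big)$, with $|a|=1$. In each case $\nabla u=(1-u^2)\,a/\sqrt2$ for some unit vector $a$. For every locally Lipschitz $v$,
$$I[v]=\frac12\Big|\nabla v-\frac{1-v^2}{\sqrt2}\,a\Big|^2+\dv\Big(\frac{v-v^3/3}{\sqrt2}\,a\Big).$$
The first term vanishes for $v=u$, so $u$ is a minimizer.\medskip

\textsc{Solutions monotone in $t$.} By Theorem \ref{thm.main}, the only other case is $Tu>0$. By the previous step, $u^+$ and $u^-$ are minimizers. Let $v-u$ have compact support. Then $\max\{v,u^+\}-u^+$ has compact support, and
$$I[\min\{v,u^+\}]+I[\max\{v,u^+\}]=I[v]+I[u^+]\qquad\text{a.e.}$$
Hence replacing $v$ by $\min\{v,u^+\}$ does not increase the energy. We argue in the same way with $u^-$, and so we may assume $u^-\leq v\leq u^+$. Approximating $v$ by $(1-\e)v+\e u$, we may also assume that both inequalities are strict.

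Since $Tu>0$, we can then write $v(\xi)=u^{\tau(\xi)}(\xi)$, where $\tau$ is Lipschitz with compact support. Evaluating at $s=\tau(\xi)$, we have $\nabla v=\nabla u^s+\de_su^s\,\nabla\tau$. By \eqref{eq.noether},
$$I[v]\geq\Big(I[u^s]+\de_su^s\langle\nabla u^s,\nabla\tau\rangle\Big)\Big|_{s=\tau}=I[u]+\dv\int_0^{\tau}\de_su^s\,\nabla u^s\,\d s.$$
The last field has compact support, so $u$ is a minimizer.\medskip

\textsc{The energy bound.} We compare $u$ with $(1-\zeta)u+\zeta$, where $\zeta:=\min\{1,(R+1-\varrho)^+\}$. The energy density of this function vanishes in $\{\varrho<R\}$ and is bounded in $\{R<\varrho<R+1\}$, a set of measure at most $CR^3$. Since $I[u]\geq0$, the bound follows.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm.liouville})]
We first check \eqref{eq.series}, and then we examine the resulting alternatives.\medskip

\textsc{The series diverges.} We may assume that $u$ is not constant. Let $M:=\sup u$ and $w:=(M-u)^2$. Then $w$ is bounded, and
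$$\DH w=2|\nabla u|^2+2(M-u)f(u)\geq2|\nabla u|^2.$$
The representation formula (A3), evaluated at the origin, shows that $\int|\nabla u|^2\varrho^{2-Q}\,\d\xi<\infty$. Moreover $\sum_{j\geq1}2^{j(2-Q)}\eta_{2^j}^2\leq C\varrho^{2-Q}$. As $Q\leq6$, we infer that
$$\sum_{j\geq1}16^{-j}\EE(2^j)\leq\sum_{j\geq1}2^{j(2-Q)}\EE(2^j)<\infty.$$
By the Cauchy--Schwarz inequality and Theorem \ref{thm.vertical},
$$\Big(\sum_{j=1}^l\frac1j\Big)^2\leq\sum_{j=1}^l\frac{\EE(2^j)}{16^j}\,\sum_{j=1}^l\frac{16^j}{j^2\,\EE(2^j)}\leq C\sum_{j=1}^l\frac{4^j}{\SS(2^j)}.$$
Hence \eqref{eq.series} holds. By Theorem \ref{thm.MP}, either $Tu\equiv0$ or $Tu$ never vanishes.\medskip

\textsc{Both alternatives are impossible.} If $Tu\equiv0$, then $u$ is constant by Lemma \ref{lem.flat}. If $Tu>0$, the same lemma shows that $u^-$ and $u^+$ are constants $m<M$. We multiply \eqref{eq.noether} by a non-negative $\zeta\in C_0^\infty(\HH^n)$ and integrate in $\xi$ and $s$. Since $\de_su^s>0$, we get
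$$\big|F(M)-F(m)\big|\int\zeta\,\d\xi\leq(M-m)\,\sup|\nabla u|\int|\nabla\zeta|\,\d\xi.$$
Replacing $\zeta$ by $\zeta(z/R,t/R^2)$ and letting $R\to\infty$ gives $F(M)=F(m)$. Since $f\geq0$, it follows that $f=0$ on $[m,M]$. Thus $\DH u=0$, and $u$ is constant by (A3). In both cases we have reached a contradiction.
\end{proof}

\appendix
\section{Appendix: some standard facts}
We state here the known results used above, and we prove two routine lemmas.

\subsection*{Regularity and Potential Theory}
\begin{itemize}
\item[(A1)] Under (H1) and (H2), every derivative $X_{i_1}\cdots X_{i_k}u$ is bounded in $\HH^n$, and the left translates of $u$ form a precompact set in $C^\infty_{\mathrm{loc}}(\HH^n)$. This follows from the interior estimates of \cite{Fo}, by bootstrap and left-invariance.

\item[(A2)] For every $A>0$ there is $K=K(n,A)$ with the following property. If $c$ is smooth, $|c|\leq A$, and $h\geq0$ solves $\DH h+ch=0$ in $\xi\circ\{\varrho<2\}$, then $|\nabla h(\xi)|\leq Kh(\xi)$. This combines the Harnack inequality of \cite{CGL} with the interior estimates of \cite{Fo}. In particular, by integration along horizontal curves, a non-negative entire solution is either positive or identically zero.

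\item[(A3)] The fundamental solution of $-\DH$ is $\Gamma(z,t)=c_n(|z|^4+16t^2)^{(2-Q)/4}$, with $c_n>0$. If $w$ is smooth and bounded above in $\HH^n$, and $\DH w\geq0$, then
$$w(\xi)=\sup_{\HH^n}w-\int_{\HH^n}\Gamma(\xi^{-1}\circ\xi')\,\DH w(\xi')\,\d\xi'.$$
In particular, bounded solutions of $\DH w=0$ are constant. See \cite[Theorem 3.1]{BiLa} or \cite[Chapter 9]{BLU}.
\end{itemize}

\subsection*{Stable solutions}
\begin{lemma}\label{lem.positive}
The solution $u$ is stable if and only if it has a positive Jacobi field.
\end{lemma}
\begin{proof}
If $\omega$ is a positive Jacobi field, the integral in Definition \ref{def.stable} equals $\int\omega^2|\nabla(\varphi/\omega)|^2\,\d\xi\geq0$.

Conversely, let $u$ be stable and let $k\in\mathbb N$. Since $f'(u)$ is bounded, the quadratic form of $-L+1/k$ is coercive on the horizontal Sobolev space of $\HH^n$. Choose $g_k\in C_0^\infty(\{\varrho>k\})$ with $g_k\geq0$ and $g_k\not\equiv0$, and solve $(-L+1/k)\omega_k=g_k$ in that space. The solution is smooth by hypoellipticity. It is non-negative, as one sees by testing with its negative part, and hence positive by the strong maximum principle \cite{Bo}. By (A2) and interior estimates, a subsequence of $\omega_k/\omega_k(0)$ converges locally to a positive Jacobi field.
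\end{proof}

\begin{lemma}\label{lem.flat}
Let $u$ be stable and independent of $t$.
\begin{itemize}
\item[\emph{1.}] If $n=1$, then $u$ is constant or planar.
\item[\emph{2.}] If $n\leq2$ and $f\geq0$, then $u$ is constant.
\end{itemize}
\end{lemma}
\begin{proof}
The function $u=u(z)$ solves $\Delta u+f(u)=0$ in $\R^{2n}$. We insert $\varphi(z)\psi(t/R)$ in Definition \ref{def.stable}, divide by $R$ and let $R\to\infty$. This shows that $u$ is stable in the Euclidean sense.

Statement 1 is then the classical theorem on bounded stable solutions in the plane \cite{BCN,GG,FSV}. We recall the reason. There is a positive Euclidean Jacobi field $\omega(z)$, and the integral of $|\nabla u|^2$ over a disc of radius $R$ is $O(R^2)$. The argument of Section \ref{sec.MP}, applied to each partial derivative, shows that $\nabla u/\omega$ is a constant vector. Hence $u$ is constant or planar.

Statement 2 follows from \cite[Theorem 1]{DF}: if $f\geq0$ is locally Lipschitz and $N\leq10$, every stable $C^2$ solution of $\Delta u+f(u)=0$ in $\R^N$ which is bounded below is constant.
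\end{proof}

\end{document}
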